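\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\comp}{\mathrm{comp}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Certify}{\textsc{Certify}}
\newcommand{\Grow}{\textsc{Grow}}

\title{\Large Quasi-polynomial-time Exact Algorithm and Efficient Approximation Scheme\\ for Minimum $k$-cut in Planar and Minor-free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

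\begin{document}
\maketitle

\begin{abstract}
In the $k$-cut problem we delete edges of minimum total weight so that a given graph falls into $k$ connected components. Bateni, Farhadi and Hajiaghayi gave a polynomial-time approximation scheme for planar and minor-free graphs, and pointed out that it was unknown whether the planar problem is NP-hard. We solve the problem \emph{exactly} in quasi-polynomial time in every class of graphs that excludes a minor, for arbitrary $k$ and arbitrary weights. Hence it is not NP-hard there unless all of NP is solvable in quasi-polynomial time. We also give a randomized approximation scheme with running time $f(\epsilon)\,n^{O(1)}$. Both results are of the best possible type: unless $\mathsf{FPT}=\mathsf{W[1]}$, planar $k$-cut has neither a polynomial-time algorithm nor a fully polynomial-time approximation scheme. As a by-product, minimum bisection and densest $k$-subgraph are solvable in quasi-polynomial time in planar graphs.
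\end{abstract}

\section{Introduction}

An instance of the \emph{$k$-cut problem} consists of an edge-weighted graph on $n$ vertices and an integer $k$. We look for the lightest set of edges whose deletion leaves $k$ connected components.

Goldschmidt and Hochbaum~\cite{GH} showed that the problem is NP-hard in general graphs and polynomial for fixed $k$. Gupta, Harris, Lee and Li~\cite{GHLL} brought the running time down to about $n^k$, and Li and Vaughn~\cite{LV} and Vaughn~\cite{Vau} recently gave faster algorithms. The exponent has to grow with $k$ unless $\mathsf{FPT}=\mathsf{W[1]}$~\cite{Dow}. In polynomial time one can achieve approximation factor $2$~\cite{SV}, which is optimal under the Small Set Expansion Hypothesis~\cite{Man}.

For planar and minor-free graphs, Bateni, Farhadi and Hajiaghayi~\cite{BFH} gave a polynomial-time approximation scheme (PTAS) with running time $n^{\mathrm{poly}(1/\epsilon)}$. They noted that NP-hardness of the planar problem was open. Dynamic programming over a tree decomposition solves these instances exactly in time $2^{O(\sqrt n\log n)}$, and we know of no earlier bound of the form $2^{n^{o(1)}}$.

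We first remove $\epsilon$ from the exponent of $n$. This is a short step from known results, and it is taken in Section~\ref{sec:eptas}.

\begin{theorem}\label{thm:eptas}
For every fixed graph $H$, a randomized algorithm finds with high probability a $(1+\epsilon)$-approximate $k$-cut of an $H$-minor-free graph in time $(1/\epsilon)^{O(1/\epsilon^3)}n^{O(1)}$.
\end{theorem}

Our main result, proved in Section~\ref{sec:exact}, removes the error altogether.

\begin{theorem}\label{thm:exact}
For every fixed graph $H$, a deterministic algorithm finds a minimum $k$-cut of an $H$-minor-free graph in time $2^{O(\log^{11}n)}$, for all $k$ and all edge weights.
\end{theorem}

Thus the problem is not NP-hard in any of these classes unless NP has quasi-polynomial-time algorithms. In Section~\ref{sec:hard} we show that it is nevertheless unlikely to be polynomial.

\begin{theorem}\label{thm:hard}
Deciding whether a graph $G_0$ has a clique of size $p$ reduces in time $2^{O(p^2)}|V(G_0)|^{O(1)}$ to $k$-cut in a connected planar graph with integer weights of size $O(n)$. Hence, unless $\mathsf{FPT}=\mathsf{W[1]}$, planar $k$-cut has no polynomial-time algorithm and no fully polynomial-time approximation scheme.
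\end{theorem}

Under the two assumptions above, planar $k$-cut is therefore NP-intermediate. One step of the reduction also carries our algorithm over to two other problems.

\begin{corollary}\label{cor:bis}
Minimum bisection and densest $k$-subgraph in unweighted planar graphs can be solved in time $2^{O(\log^{11}n)}$.
\end{corollary}

We do not determine the best power of $\log n$ in Theorem~\ref{thm:exact}, nor the best dependence on $\epsilon$ in Theorem~\ref{thm:eptas}. Our lower bound uses edge weights and says nothing about unweighted simple graphs.

The exact algorithm rests on an exchange argument. A local change to the optimum either creates $j$ components at some cost or gives up $j$ components for some saving. Among $O(\log n)$ changes at separate places, two subsets have the same total $j$. So some choice of directions for these changes would improve the optimum, and is therefore impossible. This is a bound on a VC dimension. It lets us answer a very long list of local questions about the optimum after guessing only polylogarithmically many bits. This part works in any graph. We use the excluded minor to show that polylogarithmically many such lists reveal the whole optimum.

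\subsection{Related Works}

Lokshtanov, Saurabh and Surianarayanan~\cite{LSS} gave a $(1+\epsilon)$-approximation for general graphs in time $(k/\epsilon)^{O(k)}n^{O(1)}$. Theorem~\ref{thm:eptas} uses it inside the greedy algorithm of~\cite{BFH}. Kawarabayashi and Thorup~\cite{KT} showed that $k$-cut is fixed-parameter tractable in the number of cut edges, and hence in $k$ for unweighted simple minor-free graphs. In the multiway cut problem the $k$ vertices to be separated are prescribed. That problem has a PTAS in planar graphs~\cite{BHKM}, but in contrast to Theorem~\ref{thm:exact} it is NP-hard there~\cite{Dah}.

The complexity of planar minimum bisection is an old question; see Papadimitriou and Sideri~\cite{PS}. Fox, Klein and Mozes~\cite{FKM} gave a bicriteria approximation scheme. Planar densest $k$-subgraph is NP-hard if the subgraph must be connected~\cite{KB}. Without this requirement, Bentert, Fomin and Golovach~\cite{BFG} recently solved it in time $2^{\tilde O(\sqrt k)}n^{O(1)}$.

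We borrow several ideas. The pigeonhole step is in the spirit of Eisenbrand and Shmonin~\cite{ES}. Predicting labels by counting shattered sets comes from the work of Alon, Hanneke, Holzman and Moran~\cite{AHHM} on partial concept classes. Branching on a vertex of high degree is the method of Kleitman and Winston~\cite{KW}. Our reduction starts from the grid formulation of Clique used by Marx~\cite{Marx}.

\section{Preliminaries}

The excluded minor $H$ is fixed, and hidden constants may depend on it. Weights are positive integers, and we omit factors polynomial in their bit length. We allow $G=(V,E;w)$ to be disconnected. The weight of a partition of $V$ is the weight of the edges between its classes. A \emph{minimum $k$-cut} is a lightest partition into at least $k$ classes. Equivalently, it is a lightest edge set whose removal leaves at least $k$ components.

We write $\comp(G)$ for the number of components. The \emph{rank} of $X\subseteq E$ is $r(X)=|V|-\comp((V,X))$. For $U\subseteq V$, the set $N(U)$ consists of the vertices outside $U$ with a neighbor in $U$. Two vertex sets \emph{touch} if they intersect or an edge joins them.

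We use three known results. The first follows by applying the separator theorem of~\cite{AST} recursively, as in~\cite{Fre}; see~\cite[Lemma 4.3]{BFH}.

\begin{theorem}\label{thm:sep}
There is a constant $c$ such that, for $0<\delta<1$, every $H$-minor-free graph on $b$ vertices has a set of at most $\delta b$ vertices whose removal leaves components of size at most $c/\delta^2$.
\end{theorem}

\begin{theorem}[\cite{LSS}]\label{thm:lss}
In any weighted graph, a $(1+\epsilon)$-approximate $k$-cut can be found with constant success probability in time $(k/\epsilon)^{O(k)}n^{O(1)}$.
\end{theorem}

In a tree decomposition, an \emph{adhesion set} is the intersection of two adjacent bags. The \emph{torso} of a bag is the subgraph it induces, with its adhesion sets made into cliques. Let $\cL(\lambda)$ be the class of graphs in all of whose minors every ball of radius $r$ has treewidth at most $\lambda r$. Let $\cK(\lambda,\mu)$ be the class of graphs with a tree decomposition in which every torso belongs to $\cL(\lambda)$ after the deletion of at most $\mu$ \emph{apex} vertices.

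\begin{theorem}[Grohe~{\cite[Section 4]{Gro}}]\label{thm:grohe}
There are $\lambda,\mu$ such that $\cK=\cK(\lambda,\mu)$ contains all $H$-minor-free graphs. The class $\cK$ is minor-closed. For a graph in $\cK$, such a decomposition can be computed in polynomial time, and its torsos have no clique of size $\lambda+\mu+2$.
\end{theorem}

The apex vertices can be found by exhaustive search, since membership in the minor-closed class $\cL(\lambda)$ is decidable in polynomial time. Every clique lies in a bag, so $\cK$ excludes the minor $K_{\lambda+\mu+2}$. By~\cite{Tho}, all graphs in $\cK$ can then be colored with a constant number $\chi$ of colors.

\section{Efficient Approximation Scheme}\label{sec:eptas}

The \emph{gain} of an edge set $S$ in $G$ is $\comp(G-S)-\comp(G)$. Let $\opt_a(G)$ be the least weight of a set with gain at least $a$. Theorem~\ref{thm:lss} approximates $\opt_a(G)$ in time $(a/\epsilon)^{O(a)}n^{O(1)}$, after we link the components of $G$ by very heavy edges. By putting edges back we can make the gain exactly $a$. By repetition we may assume that all calls succeed. Let $0<\epsilon\le 1/2$, $\delta=\epsilon/(1+\epsilon)$ and $h=\lceil c/\delta^2\rceil$.

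\begin{algorithm}[ht]
\caption{Efficient Approximation Scheme for Minor-free Graphs}\label{alg:eptas}
\begin{enumerate}
\item Let $C=\emptyset$. Throughout, $d$ denotes $k-\comp(G-C)$.
\item While $d>h/\epsilon+h$: for $a=1,\dots,h$ find a set $C_a$ of gain $a$ in $G-C$ with weight at most $(1+\epsilon)\opt_a(G-C)$, and add to $C$ the one that minimizes $w(C_a)/a$.
\item Add to $C$ a set of gain $d$ and weight at most $(1+\epsilon)\opt_d(G-C)$, and return $C$.
\end{enumerate}
\end{algorithm}

The next lemma is a version of~\cite[Theorem 4.2 and Lemma 4.4]{BFH}. We include a proof in the appendix.

\begin{lemma}\label{lem:density}
Let $S$ have gain $b\ge1$ in an $H$-minor-free graph $G$. Then $\opt_a(G)/a\le(1+\epsilon)w(S)/b$ for some $a\le h$. Moreover, $\opt_d(G)\le(1+\epsilon)^2\,d\,w(S)/b$ whenever $h/\epsilon\le d\le b$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:eptas}]
We maintain an edge set $S$ of gain $b\ge d$ in $G-C$ such that
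\begin{equation}\label{eq:inv}
\frac{w(C)}{(1+\epsilon)^2}+\frac{d\,w(S)}{b}\le\OPT .
\end{equation}
Initially $S$ is an optimal solution. Consider an iteration that adds $C_a$, and put
\[
\eta=\frac1{1+\epsilon}\,\min_{i\le h}\frac{\opt_i(G-C)}{i}.
\]
Then $w(C_a)\le(1+\epsilon)^2a\eta$, and $\Delta=w(S)/b-\eta\ge0$ by Lemma~\ref{lem:density}. Let $p\le a$ be the gain of $S\cap C_a$ in $G-C$, so that $w(S\cap C_a)\ge p\eta$. The number of components is a supermodular function of the deleted edges. Hence $S\setminus C_a$ has gain at least $b-p\ge d-a>0$ in $G-C-C_a$. Replacing $S$ by $S\setminus C_a$ preserves~\eqref{eq:inv}, because
\[
a\eta+(d-a)\frac{w(S)-p\eta}{b-p}=\frac{d\,w(S)}b-a\Delta+\frac{d-a}{b-p}\,p\Delta\le\frac{d\,w(S)}b .
\]
If the loop is never entered, the output is a $(1+\epsilon)$-approximation. Otherwise $d>h/\epsilon$ in Step~3, and Lemma~\ref{lem:density} and~\eqref{eq:inv} bound the output by $(1+\epsilon)^3\OPT$. Every call to Theorem~\ref{thm:lss} asks for gain $O(1/\epsilon^3)$. Rescaling $\epsilon$ finishes the proof.
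\end{proof}

\section{Exact Algorithm in Quasi-polynomial Time}\label{sec:exact}

For the sake of recursion we solve a slightly more general problem. An instance is a graph $G$ with a vertex $z$ such that $G-z\in\cK$. In this section $n=|V|-1$ is the \emph{size} of the instance. Instances of constant size are solved by brute force.

We prepare an instance as follows. Merge parallel edges, compute the decomposition of $G-z$ from Theorem~\ref{thm:grohe}, and make every adhesion set a clique by adding edges of weight zero. The torsos do not change, so $G-z$ stays in $\cK$. Then, if there are $m$ edges, replace the weight $w_i$ of the $i$th edge by $2^{m+1}w_i+2^i$. Now all weights are positive, distinct edge sets have distinct weights, and an optimal partition is also optimal for the old weights. Let $F$ be the unique lightest edge set whose removal leaves at least $k$ components. We call the components of $G-F$ the \emph{parts}. The edges between parts are exactly those of $F$.

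Algorithm~\ref{alg:exact} outlines a procedure that makes guesses; its terms are defined below. We run it for all possible guesses and keep the lightest output with at least $k$ classes. So it suffices to show that some sequence of guesses outputs the parts.

\begin{algorithm}[ht]
\caption{Exact Algorithm for Minor-free Graphs (one sequence of guesses)}\label{alg:exact}
\begin{enumerate}
\item Prepare the instance and build the regions (Section~\ref{sec:regions}).
\item For each depth of regions, from the deepest to the top:
\begin{enumerate}
\item Perform $\lfloor\log_2n\rfloor+1$ \emph{rounds}. A round runs \Grow\ in separating mode and then in joining mode (Sections~\ref{sec:grow} and~\ref{sec:final}).
\item Call \Certify\ on the closing tests (Section~\ref{sec:final}).
\end{enumerate}
\item Return the finest partition of $V$ into closed sets.
\end{enumerate}
\end{algorithm}

\subsection{Tests and Exchanges}

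A test is a local question about the parts.

\begin{definition}[Test]
A test has a nonempty connected \emph{support} $U\subseteq V\setminus\{z\}$ and a \emph{boundary} $D\subseteq V\setminus U$. There are two kinds.
\begin{itemize}
\item A \emph{joining test} has $D\neq\emptyset$. It is \emph{true} if some part $S$ contains $D$ and $U$ is a component of $G[S]-D$. It is \emph{violated} if some part contains $D$ but does not contain $U$.
\item A \emph{separating test} also specifies a partition of $U$ into connected \emph{cells}. It is \emph{true} if the cells are the components of $G[U]-F$ and some part disjoint from $U$ contains $N(U)\setminus D$. It is \emph{violated} if some part is disjoint from $D$, meets $U$, and is not contained in a cell.
\end{itemize}
\end{definition}

A test may be neither true nor violated, but it cannot be both. For a true separating test, this is because a part that avoids $D$ and meets $U$ avoids $N(U)$, and so is a cell. Our goal is to accept many true tests and no violated one.

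Each test has a \emph{local graph} and some \emph{items}, which we define next.

For a joining test, the local graph is $G[U\cup D]$ with $D$ identified to one vertex $z'$ and loops removed. If it is disconnected, the test is not true and we reject it at once. For $1\le j\le|U|$, let $c_j$ be the weight of its minimum $(j+1)$-cut.

For a separating test with $q$ cells, the local graph is $G[U\cup(N(U)\setminus D)]$ with each cell contracted, $N(U)\setminus D$ identified to one vertex $z'$, and loops removed. If $N(U)\subseteq D$, then $z'$ is a new isolated vertex. If the local graph has no edge, then $U$ is one cell and $N(U)\subseteq D$. Such a test is not violated and we accept it at once. For $1\le j\le q$, let $c_j$ be the largest weight of an edge set of rank at most $j$ in the local graph. This is its total weight minus the weight of its minimum $(q+1-j)$-cut.

In both cases the items of the test are the pairs $(j,c_j)$, each tagged with its test. The local graph minus $z'$ is a minor of $G[U]$. So the items can be computed by solving instances of size at most $|U|$.

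We consider two ways of changing the partition into parts. A \emph{split at $U$} takes disjoint nonempty subsets of $S\cap U$, for one part $S$, whose union is not $S$, and makes each a new class. Its cost is the weight of the newly cut edges. A \emph{merge at $U$} takes a nonempty set $Q\subseteq F$ of edges incident with $U$ and unites the classes that they join. For an item $(j,c_j)$ of a test with support $U$, we say that
\begin{itemize}
\item the sign $+$ is \emph{available} if some split at $U$ adds at least $j$ classes and costs at most $c_j$;
\item the sign $-$ is \emph{available} if some merge at $U$ removes at most $j$ classes and has $w(Q)\ge c_j$.
\end{itemize}

\begin{lemma}\label{lem:signs}
If a joining test is true, then $+$ is available for all its items. If it is violated, then $-$ is available for some item. The same holds for separating tests with the signs exchanged.
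\end{lemma}
\begin{proof}
Consider a true joining test. Take a minimum $(j+1)$-cut of the local graph and split off the classes not containing $z'$. All neighbors of $U$ in $S$ lie in $D$, so this costs exactly $c_j$.

Consider a violated joining test, and let $j\ge1$ be the number of parts that meet $U$ and do not contain $D$. The parts divide the local graph into $j+1$ classes. The edges $Q$ between these classes weigh at least $c_j$, and $Q\ne\emptyset$ because the local graph is connected. Merging along $Q$ removes at most $j$ classes.

Consider a true separating test. Every edge of the local graph lies in $F$, and each of its vertices represents a subset of a part. So merging along a heaviest edge set of rank at most $j$ removes at most $j$ classes.

Finally, let the part $S$ violate a separating test and meet $i$ cells. If $S\not\subseteq U$, split off its $j=i$ intersections with the cells. As $S$ avoids $D$, the newly cut edges are edges of the local graph among these cells and $z'$. If $S\subseteq U$, then $i\ge2$. Split off $j=i-1$ of the intersections; the newly cut edges run among the $i$ cells. In both cases these edges have rank at most $j$ in the local graph, so they weigh at most $c_j$.
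\end{proof}

Two tests, or two items, \emph{touch} if their supports do. In particular a test touches itself. A set of items is \emph{independent} if no two of them touch. An independent set of items with a sign $\sigma$ on each is \emph{consistent} if it has no nonempty subset with $\sum\sigma j=0$ and $\sum\sigma c_j\le0$.

\begin{lemma}\label{lem:exchange}
An independent set of items with available signs is consistent.
\end{lemma}
\begin{proof}
Take a nonempty subset with $\sum\sigma j=0$. Perform all its splits and then all its merges.

No part is used up by the splits. Indeed, let $S$ be split at $U$. If $S\subseteq U$, then $S$ meets no other support. Otherwise the connected set $S$ has a vertex in $N(U)$, which lies in no support. Hence the numbers of new classes add up.

The edges of a merge at $U$ have their ends in $U\cup N(U)$, and no split has moved these vertices. So the merges remove at most the sum of their values $j$ many classes. Their edge sets are disjoint.

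The result has at least $k$ classes and weighs at most $w(F)+\sum\sigma c_j$. At least one merge was made, so its set of cut edges differs from $F$ and is strictly heavier. Thus $\sum\sigma c_j>0$.
\end{proof}

\subsection{Certifying Tests}

\begin{theorem}\label{thm:certify}
There is a procedure \Certify\ that receives a list of $M=2^{O(\log^2n)}$ tests and accepts some of them. It guesses $O(\log^7n)$ bits, solves $O(Mn)$ instances of size at most $n/2$, and uses $2^{O(\log^3n)}$ further time. For every set $\cT$ of true tests from the list with pairwise disjoint supports, some guess makes it accept all of $\cT$ and no violated test.
\end{theorem}
\begin{proof}
The graph that records which tests of $\cT$ touch is a minor of $G-z$, so it is $\chi$-colorable. We run the procedure below $\chi$ times and accept every test accepted in some run. We may therefore assume that no two tests of $\cT$ touch.

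At most one test of $\cT$ has $|U|>n/2$. We guess it, accept it, and reject all other tests with $|U|>n/2$. We compute the items of the remaining undecided tests recursively and call these tests \emph{live}.

\emph{Predicting signs.} Fix the current set of live tests and consider only their items. For a signed independent set $\Sigma$, let $s(\Sigma)$ count the sets $I$ of items, none touching an item of $\Sigma$, such that $I$ is independent and $\Sigma\cup I$ is consistent for \emph{every} signing of $I$. If $\Sigma$ is consistent, then $I=\emptyset$ is counted and $s(\Sigma)\ge1$.

Choose $d=O(\log n)$ with $2^d>dn+1$. Among any $d$ items, two different subsets have the same sum of $j$. Remove their common items, and sign what remains of one subset by $+$ and of the other by $-$. This signing or its reverse is inconsistent. So only sets with fewer than $d$ items are counted, and $s(\emptyset)\le(Mn+1)^d\le2^L$ for some $L=O(\log^3n)$.

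If an item $u$ touches no item of $\Sigma$, then
\begin{equation}\label{eq:halve}
s(\Sigma\cup\{+u\})+s(\Sigma\cup\{-u\})\le s(\Sigma).
\end{equation}
Indeed, a set $I$ counted by either term on the left is counted on the right. If it is counted by both, then $I\cup\{u\}$ is counted on the right as well. The \emph{prediction} of $\Sigma$ for $u$ is the sign with the larger term in~\eqref{eq:halve}, with ties going to $+$.

Start from $\Sigma=\emptyset$. As long as some item not touching $\Sigma$ has an available sign opposite to its prediction, add it to $\Sigma$ with that sign. Each addition at least halves $s(\Sigma)$, while $\Sigma$ stays consistent by Lemma~\ref{lem:exchange}. So the process stops with $|\Sigma|\le L$. For the final $\Sigma$, every available sign of an item not touching $\Sigma$ equals its prediction. The algorithm cannot run this process, but it can guess the final $\Sigma$ and compute its predictions by brute force in time $2^{O(\log^3n)}$.

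\emph{Halving the live tests.} We work in phases. Suppose $m$ tests are live at the start of a phase.

First, while some live test touches more than $m/(2L)$ live tests, take the first such test. If it belongs to $\cT$, accept it and reject all other live tests that it touches. Otherwise reject it. No member of $\cT$ is rejected. The first alternative occurs at most $2L$ times, so we can carry out this step by guessing the list of tests for which it occurs.

Second, guess the set $\Sigma$ above for the tests that are still live, and decide every live test that touches no item of $\Sigma$. A joining test is accepted if all its items are predicted $+$. A separating test is accepted if all its items are predicted $-$. The others are rejected. By Lemma~\ref{lem:signs}, this accepts the true tests and rejects the violated ones.

At most $L\cdot m/(2L)=m/2$ tests stay live. So there are $O(\log M)$ phases. Each guesses $O(L\log(Mn))$ bits, for a total of $O(\log^7n)$.
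\end{proof}

From now on we consider only guesses for which no violated test is accepted.

\subsection{Regions and Chunks}\label{sec:regions}

A vertex set is \emph{closed} if it contains $U$ whenever it contains $D$, for every joining test $(U,D)$ accepted so far. Closed sets are preserved by intersection. Let $\cl(X)$ be the smallest closed set containing $X$. For a partition $\pi$ of a subset of $V$, let $\cR(\pi)$ be the finest partition of $V$ into closed sets in which each block of $\pi$ lies within one class. Both are easy to compute. Every part $S$ is closed, so $X\subseteq S$ implies $\cl(X)\subseteq S$.

The \emph{regions} form a rooted forest. The top regions are the components of $G-z$. For a region $C$, choose a bag $\beta$ such that every component of $G[C]-\beta$ has at most $|C|/2$ vertices. These components are the \emph{children} of $C$. Let $W$ be the set of non-apex vertices of $\beta$ in $C$, and put
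\[
A=N(C)\cup\big((C\cap\beta)\setminus W\big).
\]
Then $G[W]\in\cL(\lambda)$. The neighbors of a child lie in $W\cup A$. Those in $\beta$ lie in one adhesion set, so they form a clique of constant size. Hence the forest has depth $O(\log n)$, and $|A|=O(\log n)$.

For $P\subseteq W$, let $P^+$ be the union of $P$ and all children adjacent to $P$. The clique property gives
\begin{equation}\label{eq:plus}
N(P^+)\subseteq A\cup(N(P)\cap W).
\end{equation}
It also shows that $P_1^+\cap P_2^+=\emptyset$ if $P_1$ and $P_2$ do not touch.

\begin{definition}[Solved region]
A region $C$ is \emph{solved} if
\begin{enumerate}
\item[(i)] $S\cap C\subseteq\cl(S\cap N(C))$ for every part $S$ that meets $N(C)$, and
\item[(ii)] every part $S\subseteq C$ equals $\cl(\{v\})$ for some $v\in S$.
\end{enumerate}
\end{definition}

A solved region stays solved. We treat all regions of one depth together, assuming that their children are solved.

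For such a region $C$, let $\pi^*$ be the partition of $A$ induced by the parts, and let $\cR^*=\cR(\pi^*)$. Every class of $\cR^*$ lies within a part. A \emph{chunk} of a part $S$ is a component $K$ of $G[W\cap S]$. It is \emph{finished} if $K\cup(S\cap A)$ lies within one class of $\cR^*$. By~\eqref{eq:plus}, a part that avoids $A$ and has a chunk $K$ lies in $K^+$, and so has no other chunk.

\begin{claim}\label{cl:edge}
Let $e$ be an edge inside a part $S$ with an end in $C$. Suppose that every chunk of $S$ that contains an end of $e$, or that is adjacent to a child containing an end of $e$, is finished. Then the ends of $e$ lie in one class of $\cR^*$.
\end{claim}
\begin{proof}
This is immediate if both ends lie in $W\cup A$. Suppose an end lies in a child $C'$. If $S\subseteq C'$, use (ii) for $C'$. Otherwise $S\cap N(C')$ is nonempty, and it lies in one class. Indeed, if $S$ meets $A$, this is the class containing $S\cap A$. If not, $S\cap N(C')$ lies in the only chunk of $S$. The class is closed, so by (i) it also contains $S\cap C'$, and hence both ends of $e$.
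\end{proof}

\subsection{Growing Sets from Atoms}\label{sec:grow}

The algorithm does not know $\pi^*$, so it keeps all possibilities side by side. A \emph{context} consists of a region $C$ of the current depth, a partition $\pi$ of $A$, and a vertex $v\in W\cup A$. At the start of a round we let $R$ be the class of $\cR(\pi)$ containing $v$, and we keep $R$ fixed during the round. The context \emph{fits} a part $S$ if $\pi=\pi^*$, $v\in S$ and $S\cap A\subseteq R$. In that case $R\subseteq S$.

The procedure \Grow\ receives a set $W'\subseteq W\setminus R$ for every context. It picks a rooted spanning tree in each component of $G[W']$; call the resulting forest $T$. An \emph{atom} is the vertex set of a downward path of $T$, or of the whole subtree below and including some vertex. There are $O(n^2)$ atoms. Put $t=14\lambda+1$ and $\ell=\lfloor\log_2n\rfloor$. For each collection $\cD$ of at most $t(\ell+1)$ atoms, \Grow\ keeps a set $Z(\cD)\subseteq W'$, which initially equals the union $\overline{\cD}$ of these atoms.

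\Grow\ then performs $\ell+1$ \emph{stages}. In a stage it forms a test for every context, every pair $\cD\subseteq\cD'$ of collections, and every component $P$ of $G[Z(\cD')\setminus\overline{\cD}]$. The test depends on the mode.
\begin{itemize}
\item In \emph{joining mode} it is a joining test with $D=R\cup\overline{\cD}$. Its support $U$ is the component of $G[\cl(P\cup D)]-D$ containing $P$.
\item In \emph{separating mode} it is a separating test with $D=(A\setminus R)\cup\overline{\cD}$. Put $D'=R\cup((N(P)\cap W)\setminus D)$. The support $U$ is the component of $G-D-\cl(D')$ containing $P$. The cells are the components of the subgraphs that the classes of $\cR(\pi)$ induce on $U$.
\end{itemize}
If there is no such $U$, or if $z\in U$, the test is dropped. \Grow\ passes all $2^{O(\log^2n)}$ tests to one call of \Certify. For each accepted test it adds $P$ to $Z(\cD)$.

In a context that fits $S$, the following hold at all times:
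\begin{equation}\label{eq:sound}
\begin{array}{ll}
\text{in joining mode,}&\overline{\cD}\subseteq S\ \Longrightarrow\ Z(\cD)\subseteq S;\\[2pt]
\text{in separating mode,}&\overline{\cD}\cap S=\emptyset\ \Longrightarrow\ Z(\cD)\cap S=\emptyset.
\end{array}
\end{equation}
Both follow because accepted tests are not violated. For the second, note that $S$ avoids $D$, and that $S$ is not contained in a cell because $v\in S\setminus U$.

We now describe the sets that \Grow\ is able to find.

\begin{definition}[Target]
A \emph{target} is a set $J\subseteq W'$, in a context that fits a part $S$, with the following two properties.
\begin{enumerate}
\item[(a)] In joining mode, $J$ is a component of $G[W\cap S]-R$. In separating mode, $J$ is a component of $G[W\setminus S]$ and every chunk that meets $J$ is finished.
\item[(b)] There are at most three disjoint connected subsets of $W\setminus J$ that together contain the outer end of every edge of $T$ leaving $J$.
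\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:atoms}
Every target can be partitioned into atoms so that the graph recording which of these atoms are adjacent in $G$ has treewidth less than $t$.
\end{lemma}
\begin{proof}
If $J$ contains a whole tree of $T$, then it equals that tree, since $J$ is connected in $G[W']$. In this case $J$ is one atom. Assume otherwise.

Call a vertex \emph{full} if its whole subtree lies in $J$. The maximal subtrees of full vertices are atoms. The root of each has a parent, which is either outside $J$ or not full. A non-full vertex of $J$ with no child outside $J$ has a non-full child; select the edge to one such child. The selected edges partition the non-full vertices of $J$ into downward paths, each ending at a vertex with a child outside $J$. These paths are the remaining atoms.

Contract each atom, and contract those sets from (b) that are adjacent to $J$. Delete the rest of $G[W]$. We obtain a connected minor of $G[W]$ that is covered by at most three balls of radius $2$. A shortest path has at most five vertices in each ball, so the diameter is at most $14$. As $G[W]\in\cL(\lambda)$, the treewidth is at most $14\lambda$.
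\end{proof}

\begin{lemma}\label{lem:grow}
Fix a family of targets. Suppose that any two of them in the same region do not touch or, in joining mode only, lie in different parts. Then for some guesses \Grow\ accepts no violated test and ends with $J\subseteq Z(\emptyset)$ for every target $J$, in its context.
\end{lemma}
\begin{proof}
We divide each target into \emph{pieces}, which are connected unions of the atoms from Lemma~\ref{lem:atoms}. The target itself is the piece of level $0$. By the treewidth bound, every piece has a \emph{separator} of at most $t$ atoms whose removal leaves components with at most half as many atoms. These components are pieces of the next level. All levels are at most $\ell$.

For a piece $P$, let $\cD$ consist of the separators of its proper ancestors, and let $\cD'$ be $\cD$ together with the separator of $P$. All neighbors of $P$ in $J$ lie in $\overline{\cD}$. We show by induction that stage $i$ can add every piece $P$ of level $\ell+1-i$ to its set $Z(\cD)$. For $i=\ell+1$ this is the lemma.

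\emph{The test is formed.} The pieces directly below $P$ were added to $Z(\cD')$ in the previous stage. So $P\subseteq Z(\cD')\setminus\overline{\cD}$. By (a), a neighbor of $P$ in $W\setminus\overline{\cD}$ lies in $R$ or outside $S$ in joining mode, and lies in $S$ in separating mode. By~\eqref{eq:sound} and $Z(\cD')\subseteq W'$, it is not in $Z(\cD')$. Hence $P$ is a component of $G[Z(\cD')\setminus\overline{\cD}]$.

\emph{The test is true in joining mode.} Here $P\cup D\subseteq S$, and $N(P^+)\cap S\subseteq D$ by~\eqref{eq:plus}. So the component of $G[S]-D$ containing $P$ lies in $P^+$. Each child $C'\subseteq P^+$ has $\emptyset\ne S\cap N(C')\subseteq P\cup D$. Since $C'$ is solved, $S\cap C'\subseteq\cl(P\cup D)\subseteq S$. Therefore $U$ is exactly this component.

\emph{The test is true in separating mode.} Here $S$ avoids $P\cup D$ and contains $D'$, and $N(P^+)\subseteq D\cup D'$ by~\eqref{eq:plus}. Let $C'\subseteq P^+$ be a child that meets $S$. As $v\in S\setminus C'$, we have $\emptyset\neq S\cap N(C')\subseteq D'$, and so $S\cap C'\subseteq\cl(D')$. Thus $\cl(D')$ and $S$ agree on $P^+\cup N(P^+)$. It follows that $U\subseteq P^+$, that $U$ avoids $S$, and that $N(U)\setminus D\subseteq S$.

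It remains to check the cells. A chunk of a part other than $S$ that meets $P$, or is adjacent to a child in $P^+$, contains a vertex of $(P\cup N(P))\cap(W\setminus S)\subseteq J$. Hence it is finished. By Claim~\ref{cl:edge}, every edge of $G[U]-F$ has its ends in one class of $\cR^*$. Conversely, no edge of $F$ does. So the cells are the components of $G[U]-F$.

\emph{The supports are disjoint.} In both modes $U\subseteq P^+\subseteq C$, and regions of the same depth are disjoint. Two pieces of the same level in one region either do not touch, or lie in different parts in joining mode. In the first case their sets $P^+$ are disjoint. In the second their supports lie in different parts. By Theorem~\ref{thm:certify}, some guess accepts all these tests.
\end{proof}

\subsection{Finishing the Algorithm}\label{sec:final}

A round first runs \Grow\ in separating mode with $W'=W\setminus R$. In each context, let $X$ be the resulting set $Z(\emptyset)$. The round then runs \Grow\ afresh in joining mode with $W'=W\setminus(R\cup X)$.

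\begin{lemma}\label{lem:round}
For some guesses, a round finishes at least half of the unfinished chunks in every region of the current depth.
\end{lemma}
\begin{proof}
Let $K$ be an unfinished chunk of a part $S$. We give it the context $(C,\pi^*,v)$, where $v\in S\cap A$ if this set is nonempty and $v\in K$ otherwise. This context fits $S$. A \emph{hole} of $K$ is a component of $G[W]-K$ adjacent to $K$. A hole is a union of chunks. We call it \emph{finished} if all these chunks are finished at the start of the round.

Let $B$ be a finished hole of $K$. If $B$ meets $S$, then $S$ has two chunks and so meets $A$. Hence $B\cap S\subseteq R$. Each component $J$ of $G[B\setminus S]$ is a component of $G[W\setminus S]$, and its neighbors in $W\setminus R$ lie in $K$. So $J$ is a target in separating mode.

A finished hole is a component of the subgraph induced by all finished chunks, and it is adjacent to exactly one unfinished chunk. So distinct finished holes do not touch, and Lemma~\ref{lem:grow} applies to all these targets together. Afterwards, in the context of $K$, the set $R\cup X$ contains every finished hole of $K$. Also $X\cap S=\emptyset$ by~\eqref{eq:sound}.

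Suppose now that $K$ has at most three unfinished holes. In joining mode, $W'$ contains $K\setminus R$ and avoids the finished holes of $K$. So an edge of $T$ leaving a component of $G[K\setminus R]$ ends in an unfinished hole, and each such component is a target. Lemma~\ref{lem:grow} applies to all these targets together. Afterwards $K\setminus R$ is covered by supports of accepted joining tests with boundary $R$. Therefore $K$ is finished.

It remains to count. Let a region have $m\ge1$ unfinished chunks. Contract each of them in $G[W]$. In each component take a minimal tree containing the contracted vertices. Every leaf is a contracted vertex, so the degrees of the contracted vertices sum to less than $2m$. An unfinished hole of $K$ contains another unfinished chunk, and the tree path to that chunk starts with an edge from $K$ into the hole. So the number of unfinished holes of $K$ is at most its degree. Hence fewer than $m/2$ chunks have four or more.
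\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
After the rounds in Step 2(a), all chunks are finished. We now define the \emph{closing tests} of Step 2(b). Take any region $C$ of the current depth, any partition $\pi$ of $A$, and any class $Q$ of $\cR(\pi)$ that meets $C$. Let $D=Q\cap N(C)$ if this set is nonempty, and otherwise let $D$ consist of one vertex of $Q\cap C$. We form the joining test $(U,D)$ for each component $U$ of $G[Q\cap C]-D$.

Consider $\pi=\pi^*$ and a part $S$ that meets $C$. By Claim~\ref{cl:edge}, every edge inside $S$ with an end in $C$ has its ends in one class. The set $S\cap N(C)$ also lies in one class. As $S$ is connected, all of $S\cap(C\cup N(C))$ lies in one class $Q\subseteq S$. So the closing tests for $\pi^*$ are true and have disjoint supports. Once they are accepted, $C$ is solved.

At the end the top regions are solved. A part that avoids $z$ lies in a top region, and the part containing $z$ equals $\cl(\{z\})$ by (i). So every part is the closure of one of its vertices, and Step~3 returns the parts.

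There are $O(\log n)$ depths, $O(\log n)$ rounds per depth and $O(\log n)$ stages per round. Hence \Certify\ is called $O(\log^3n)$ times, and $O(\log^{10}n)$ bits are guessed in total. The running time satisfies
\[
\mathrm{Time}(n)\le2^{O(\log^{10}n)}\cdot\mathrm{Time}(n/2),
\]
which gives $2^{O(\log^{11}n)}$. The weights grow by $O(n)$ bits per level of the recursion. For an $H$-minor-free input, any vertex can serve as $z$.
\end{proof}

\section{Ruling Out Polynomial Time in Planar Graphs}\label{sec:hard}

We go through an intermediate problem, \emph{planar selection}. Its input is a planar graph $\Gamma$, integers $a_e\ge1$ on the edges, integers $b_v,y_v\ge0$ on the vertices, and integers $\sigma\geq 0$ and $\theta$. All numbers are given in unary. The question is whether some $Y\subseteq V(\Gamma)$ satisfies
\[
\sum_{v\in Y}y_v^2=\sigma\qquad\text{and}\qquad\Phi(Y):=\sum_{v\in Y}b_v-\sum_{e\subseteq Y}a_e\le\theta .
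\]

\begin{lemma}\label{lem:transfer}
Planar selection reduces in polynomial time to planar $k$-cut with integer weights $O(n)$. The resulting graph is connected if $\Gamma$ is.
\end{lemma}
\begin{proof}
We replace each vertex by a large grid that must be left almost intact or be cut almost completely.

\emph{Construction.} We may assume $\sigma\le\sum y_v^2$. Let $\nu=|V(\Gamma)|$, and multiply all $a_e$, all $b_v$ and $\theta$ by $4\nu$. Put
\[
\kappa=|\theta|+2\nu+\sum a_e+\sum b_v,\qquad \ell=100\kappa^3,\qquad y=\max(1,\max_v y_v),\qquad\Lambda=y\ell^2 .
\]
Let $\ell_v=y_v\Lambda$ if $y_v>0$, and $\ell_v=\ell$ otherwise. Replace $v$ by an $\ell_v\times\ell_v$ grid with edge set $E_v$. Each of its edges has weight $\omega_v-b_v/|E_v|$, where $\omega_v=(\ell_v+1)/(2\ell_v)$. These weights lie in $(0,1]$. Since $|E_v|=2\ell_v(\ell_v-1)$, we have $\omega_v|E_v|=\ell_v^2-1$.

Replace each edge $e$ of $\Gamma$ by $a_e$ \emph{links} of weight $1$ between the top rows of the two grids. The links follow a planar embedding of $\Gamma$, and their ends in each grid are at least $16\kappa^2$ apart. Attach a pendant path of $2\nu\ell^2$ edges of weight $1$. Call this planar graph $G$, and set $\rho=\Lambda^2\sigma+\nu\ell^2$ and $k=|V(G)|-\rho$. The minimum $k$-cut has weight $w(E)-\max\{w(X):r(X)\le\rho\}$.

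\emph{From $Y$ to $X$.} Given a solution $Y$, take the grids of $Y$ and all links between them. Their rank lies between $\Lambda^2\sigma-\nu$ and $\rho$. Add path edges to obtain a set $X$ of rank exactly $\rho$. The links add at most $\nu$ to the rank, so $r(X)-w(X)\le\Phi(Y)+\nu$. Hence $w(X)\ge\rho-\theta-\nu$.

\emph{From $X$ to $Y$.} Suppose $r(X)\le\rho$ and $w(X)\ge\rho-\theta-2\nu$. Call the components that $X\cap E_v$ forms in the grid of $v$ \emph{patches}. Consider a patch $P$ with $q^2$ vertices, where $q\ge 1$ is real. It meets at least $2q$ rows and columns in total, so it has at most $2q^2-2q$ edges. Therefore its \emph{loss} satisfies
\[
f(P):=|P|-1-\omega_v|X\cap E(P)|\ \ge\ \frac{(q-1)(\ell_v-q)}{\ell_v}\ \ge\ \frac{\min(q-1,\ell_v-q)}3\ \ge\ 0 .
\]
Let $X$ contain $x$ links, and let $r'$ be their rank after the patches are contracted. Then
\begin{equation}\label{eq:loss}
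(\rho-r(X))+\sum_Pf(P)+\sum_vb_v\frac{|X\cap E_v|}{|E_v|}+r'-x=\rho-w(X)\le\theta+2\nu .
\end{equation}
All terms on the left except $-x$ are nonnegative. Hence $\rho-r(X)\le\kappa$ and $\sum f(P)\le\kappa$.

Call a patch \emph{small} if $q-1\le\ell_v-q$, and \emph{large} otherwise. A small patch has $q-1\le3f(P)$. So it has at most $16\kappa^2$ vertices, and all small patches together have rank at most $15\kappa^2$. A large patch has $q\ge\ell_v-3\kappa$, so it has at least $\ell_v^2-6\kappa\ell_v$ vertices. Each grid has at most one large patch. Let $Y$ be the set of vertices whose grid has one.

For $v\in Y$, the bound $f(P)\le\kappa$ gives $\omega_v|X\cap E_v|\ge\ell_v^2-1-7\kappa\ell_v$, and so $|X\cap E_v|/|E_v|\ge1-8\kappa/\ell$. A small patch contains at most one end of a link. So the links of $X$ with an end in a small patch are independent after the contraction, and $r'-x\ge-\sum_{e\subseteq Y}a_e$. Now~\eqref{eq:loss} yields
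\[
\Phi(Y)\le\theta+2\nu+8\kappa^2/\ell<\theta+4\nu .
\]
Both $\Phi(Y)$ and $\theta$ are multiples of $4\nu$, so $\Phi(Y)\le\theta$.

Next we compare two estimates of $r(X)$. Adding up the large patches, small patches, links and path edges gives
\[
\Big|r(X)-\Lambda^2\sum_{v\in Y}y_v^2\Big|\le7\nu\kappa y\Lambda+\nu\ell^2+15\kappa^2+\kappa+2\nu\ell^2 .
\]
Also $|r(X)-\Lambda^2\sigma|\le\kappa+\nu\ell^2$. The two right-hand sides sum to less than $\Lambda^2=y\ell^2\Lambda$. Hence $\sum_{v\in Y}y_v^2=\sigma$.

\emph{Integer weights.} The thresholds in the two directions differ by $\nu\ge1$. Multiply all weights by $2|E|$ and round up. This changes the weight of any edge set by less than half of the scaled gap, and leaves integer weights at most $2|E|=O(n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bis}]
For densest $k$-subgraph take $a_e=1$, $b_v=0$, $y_v=1$ and $\sigma=k$. For bisection take $a_e=2$, $b_v=\deg(v)$, $y_v=1$ and $\sigma=\lfloor n/2\rfloor$, so that $\Phi(Y)$ counts the edges leaving $Y$. Try all integers $\theta$ with $|\theta|\le|E(\Gamma)|$, and apply Lemma~\ref{lem:transfer} and Theorem~\ref{thm:exact}. The proof of the lemma also recovers $Y$.
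\end{proof}

\begin{lemma}\label{lem:clique}
Deciding whether $G_0$ has a clique of size $p\ge2$ reduces in time $2^{O(p^2)}|V(G_0)|^{O(1)}$ to planar selection on a connected graph.
\end{lemma}
\begin{proof}
We proceed in four steps.

\emph{Step 1: a grid of variables.} Take variables $x_{ij}\in V(G_0)^2$ for $1\le i,j\le p$. Require $x_{ii}$ to have equal coordinates, and $x_{ij}$ to be an edge for $i\ne j$. Require horizontal neighbors to share their first coordinate and vertical neighbors their second. These constraints are satisfiable exactly when $G_0$ has a $p$-clique. Identify $V(G_0)^2$ with $\{1,\dots,N\}$. Write each constraint as a penalty that is $0$ if it holds and $1$ otherwise.

\emph{Step 2: labels on a plane graph.} Put $\bar s=N+1-s$. Call a function $g(s,s')$ \emph{Monge} if
\[
c_{ij}:=g(i+1,j)+g(i,j+1)-g(i,j)-g(i+1,j+1)\ge0\qquad\text{for all }i,j<N.
\]
Obtain a plane graph $\Pi$ from the $p\times p$ grid by replacing each edge $xx'$ with two paths $x\,q\,x'$ and $x\,q'\,q''\,x'$. A \emph{labeling} gives the two ends of each edge of $\Pi$ labels $s$ and $\bar s$, for some $s$. A \emph{corner} is the angle between two consecutive edges at a vertex. We give each corner a Monge cost in its two labels $s,s'$ at that vertex.

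Every corner at a grid vertex or at a vertex $q''$ costs $(4p^2N^2+1)(s-s')^2$. Let $\varphi$ be the penalty of $xx'$. One corner at $q$ costs $\varphi(\bar s,\bar s')-2\bar s\bar s'$, and one corner at $q'$ costs $2\bar ss'$, where $s$ is the label on the edge from $x$. The other corners cost nothing. All these functions are Monge, because the mixed differences of $\varphi$ lie in $[-2,2]$. We charge the unary penalty of each variable to one edge end at its vertex.

If a squared term is nonzero, the total cost is positive. Otherwise all labels at a grid vertex are equal, and we read them as the value of its variable. Then the labels are $(\bar x,\bar x')$ at $q$ and $(\bar x,x')$ at $q'$, and these two vertices together cost $\varphi(x,x')$. Every assignment arises in this way. So a labeling of cost at most $0$ exists exactly when $G_0$ has a $p$-clique.

\emph{Step 3: reachability in a planar digraph.} For each edge $uu'$ of $\Pi$ take an $N\times N$ grid, called a \emph{diamond}. Draw it along the edge with $(1,1)$ near $u$ and $(N,N)$ near $u'$. Direct its edges away from the diagonal, and call the diagonal nodes \emph{sources}. The source $(s,s)$ stands for label $s$ at $u$ and $\bar s$ at $u'$. It reaches exactly the nodes $(i,j)$ with $\min(i,j)\le s\le\max(i,j)$. Two sides of the diamond start at each end of the edge. On either of them, the $i$th node is reached exactly when the label at that end is at most $i$.

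Each corner of $\Pi$ lies between two such sides, and each side borders one corner. Draw in the corner another $N\times N$ grid, with $(1,1)$ near the vertex and with edges directed towards increasing coordinates. Add arcs from the $i$th node of one side to $(i,1)$, and from the $j$th node of the other side to $(1,j)$. The resulting digraph is planar and weakly connected.

Choose one source in each diamond. If a corner has labels $s,s'$, then its node $(i,j)$ is reached exactly when $i\ge s$ or $j\ge s'$. Give this node the cost $c_{ij}\ge0$ of the corner's function $g$, with $c_{ij}=0$ if $i=N$ or $j=N$. The reached nodes of the corner then cost
\[
\text{const}-\sum_{i<s,\ j<s'}c_{ij}\ =\ \text{const}'+g(s,s')-g(s,1)-g(1,s').
\]
Charge the missing terms $g(s,1)$ and $g(1,s')$ and the unary penalties to the corresponding sources. Add a common constant to all sources to make their costs nonnegative. All other nodes cost $0$. We obtain a threshold $\theta_0$ such that $G_0$ has a $p$-clique exactly when some choice of one source per diamond reaches a set of cost at most $\theta_0$. Let $c^*$ be the total cost of all nodes. We may assume $0\le\theta_0\le c^*$.

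\emph{Step 4: forcing one source per diamond.} Let $\Gamma$ be the underlying graph, and number the diamonds $1,\dots,t$, where $t=O(p^2)$. Put $y_v=2^i$ for the sources of diamond $i$, and $y_v=0$ for all other nodes. Put $\sigma=\sum_{i=1}^t4^i$, $\theta=\theta_0+t(c^*+1)$ and $a_e=\theta+1$. Let $b_v$ be the cost of $v$ plus $\theta+1$ times its outdegree, plus $c^*+1$ if $v$ is a source. Then
\[
\Phi(Y)=\mathrm{cost}(Y)+(c^*+1)\cdot\#\{\text{sources in }Y\}+(\theta+1)\cdot\#\{\text{arcs leaving }Y\}.
\]
A choice of sources as in Step~3 gives a solution, namely the set that it reaches.

Conversely, if $\Phi(Y)\le\theta$, then no arc leaves $Y$, and $Y$ has at most $t$ sources. There is only one way to write $\sigma$ as a sum of at most $t$ powers of $4$, because carrying reduces the number of terms and the base-$4$ expansion has $t$ terms. So a solution $Y$ has exactly one source in each diamond. It contains everything these sources reach, and it costs at most $\theta_0$. All numbers are at most $2^{O(p^2)}N^{O(1)}$.
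\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Lemmas~\ref{lem:clique} and~\ref{lem:transfer} give the reduction. A polynomial-time algorithm for planar $k$-cut would thus make Clique fixed-parameter tractable. The optimum of our instances is an integer of size $O(n^2)$, so a fully polynomial-time approximation scheme would solve them exactly in polynomial time.
\end{proof}

\appendix
\section{Omitted proofs}

\begin{proof}[Proof of Lemma~\ref{lem:density}]
Contract every component of $G-S$, and set aside one vertex in each component of the resulting minor. Exactly $b$ vertices remain. Theorem~\ref{thm:sep} gives pairwise nonadjacent groups of these vertices, each of size at most $h$, whose total size is at least $(1-\delta)b=b/(1+\epsilon)$.

Let the weight of a group be the weight of the edges incident with it. These edge sets are disjoint subsets of $S$. Deleting them for some groups of total size $s$ has gain at least $s$, because those $s$ vertices become isolated and every component keeps the vertex that was set aside.

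Sort the groups by increasing ratio of weight to size. Every prefix then has ratio at most $(1+\epsilon)w(S)/b$. The first group proves the first assertion.

For the second, take the shortest prefix of size at least $d$. Its size is at most $d+h\le(1+\epsilon)d$, so its weight is at most $(1+\epsilon)^2d\,w(S)/b$. If there is no such prefix, then $d>b/(1+\epsilon)$, and $S$ itself has weight at most $(1+\epsilon)d\,w(S)/b$.
\end{proof}

\end{document}
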